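# The stable category of maximal Cohen–Macaulay modules does not determine a hypersurface singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension at least two we construct families of complex isolated hypersurface singularities, with arbitrarily many moduli, whose stable categories of maximal Cohen–Macaulay modules are all triangle equivalent. Thus Knörrer periodicity is not the only source of singular equivalences between complex Gorenstein singularities. The Hua–Keller reconstruction theorem fails for triangulated categories, and a singularity category can have uncountably many inequivalent dg enhancements.

## 1. Introduction

How much of a complete Gorenstein local ring $A$ is determined by the triangulated category $\underline{\mathrm{CM}}(A)\simeq D_{sg}(A)$?

Puthenpurakal [Pu] showed that it detects isolated singularities, complete intersections and their codimension, and the dimension when $A$ is not a hypersurface. For hypersurfaces, Knörrer periodicity [Kn] gives equivalences which change the dimension.

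The strongest reconstruction results use the canonical dg enhancement. Hua and Keller [HK, Theorem 5.9] recovered from it the Tjurina algebra of a complex isolated hypersurface singularity, and hence the singularity itself once the dimension is fixed. Kalck [Ka, Theorem 1.4] deduced that two such singularities have quasi-equivalent dg singularity categories only if they are related by Knörrer periodicity.

The triangulated category alone is known to suffice for simple singularities of fixed dimension (see [Ta]), and for isolated compound Du Val singularities with a crepant resolution [JKM]. Kalck [Ka, §1] records that, for complete local $\mathbb C$-algebras, Knörrer's were the only known nontrivial equivalences involving Gorenstein singularities. He also knew no singularity categories that are triangle equivalent but not quasi-equivalent. (For rings without a common base field there is Schlichting's pair $\mathbb Z/p^2$ and $\mathbb F_p[x]/(x^2)$ [Sch].)

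We show that triangulated reconstruction fails in every dimension at least two.

Let $k$ be a field of characteristic zero. Grade $P=k[x_1,\dots,x_n]$ by $\deg x_i=w_i$, where the $w_i$ are positive integers with greatest common divisor $1$. Let $Q=k[[x_1,\dots,x_n]]$, with maximal ideal $\mathfrak m$. The *order* of a series is the least degree occurring in it.

**Theorem A.** *Let $n\ge3$. Let $f\in\mathfrak m^2$ be homogeneous of degree $e$, and assume that $J=(\partial_1f,\dots,\partial_nf)$ has finite colength in $P$. If $g\in Q$ has order at least $(n-\frac13)e$, then there is a $k$-linear triangle equivalence*
$$\underline{\mathrm{CM}}\big(Q/(f)\big)\simeq\underline{\mathrm{CM}}\big(Q/(f+g)\big).$$
*It matches the objects corresponding to the residue fields.*

The top degree of $P/J$ is $ne-2\sum w_i$. So the theorem applies to nontrivial deformations of $f$ as soon as $\sum w_i\le e/6$.

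**Theorem B.** *Let $k=\mathbb C$ and $n\ge3$.*

1. *For $e\ge 6n$, the complete local rings defined by*
$$x_1^e+\dots+x_n^e\qquad\text{and}\qquad x_1^e+\dots+x_n^e+(x_1\cdots x_n)^{e-2}$$
*have triangle equivalent stable categories. They have different Tjurina numbers and are not isomorphic, even as abstract rings.*
2. *For every $r$ there is a family of isolated hypersurface singularities of dimension $n-1$, parametrized by $\mathbb C^r$, in which all stable categories are $\mathbb C$-linearly triangle equivalent and each isomorphism class of $\mathbb C$-algebras occurs only finitely often.*

The first example is the pair of normal surface singularities $x^{18}+y^{18}+z^{18}$ and $x^{18}+y^{18}+z^{18}+(xyz)^{16}$. In particular, the stable category does not detect quasi-homogeneity.

**Corollary C.** *In every dimension at least two there is a complex isolated hypersurface singularity whose singularity category has uncountably many pairwise non-quasi-equivalent $\mathbb C$-linear dg enhancements.*

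These categories are Hom-finite, Krull–Schmidt and Calabi–Yau. Our method does not decide the case of plane curves.

**Method.** The deformation $f+g$ is given by a Hochschild cocycle of arity zero, namely multiplication by $g$. On a suitable model of the category of matrix factorizations, we represent the same class by a cocycle $\eta$ with components only in arities $n$ and $n+1$. It vanishes whenever one of its arguments is a value of $\eta$. Adding $\eta$ to the operations therefore gives an actual $A_\infty$-category, with no convergence problem. We show that its triangulated category is unchanged (§5) and that it is quasi-equivalent to the category of matrix factorizations of $f+g$ (§§6–7).

The idea of changing an enhancement by a high-arity cocycle built from derivations of a field is due to Rizzardo and Van den Bergh [RV]; see also [RSV]. The resolution in §3 is an elementary substitute for Parshin–Beilinson adeles. Lemma 4.2 was suggested by the fact that the conductor of a Gorenstein curve annihilates its stable category (see [Es]). The weight argument in §7 is in the spirit of [Se2].

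Through §7 we keep the hypotheses of Theorem A and put
$$\ell=\lfloor e/3\rfloor,\qquad N=ne-\ell .$$
Thus $g$ has order at least $N$. The series $f+g$ has an isolated singularity, since its partial derivatives have initial forms $\partial_if$.

## 2. Conventions and quoted results

Dg and $A_\infty$-categories are $k$-linear and $\mathbb Z/2$-graded, and we use the Koszul sign rule. We write $|a|$ for parity. The word *degree* refers to gradings derived from the $w_i$. Brackets are graded commutators, and $\operatorname{ad}(u)=[u,-]$.

A matrix factorization of $F$ is a finite free module $X=X^0\oplus X^1$ with an odd endomorphism $D$ such that $D^2=F$. Those over $Q$ form a dg category $\mathrm{MF}(F)$ with differential $d=[D,-]$. We use the following standard results, where $F\in\mathfrak m^2$ has an isolated singularity.

**(F1)** [Ei, Bu] The category $H^0\mathrm{MF}(F)$ is triangle equivalent to $\underline{\mathrm{CM}}(Q/(F))$. It is idempotent complete, since $Q$ is complete.

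**(F2)** [Dy, §§4–5] Write $F=\sum x_iF_i$. The factorization
$$K_F=\Big(Q\otimes\textstyle\bigwedge(\theta_1,\dots,\theta_n),\ \sum_i x_i\frac{\partial}{\partial\theta_i}+F_i\theta_i\Big)$$
corresponds to the residue field and split-generates $H^0\mathrm{MF}(F)$. The projection $K_F\to k$ induces a quasi-isomorphism $\operatorname{End}(K_F)\to\operatorname{Hom}_Q(K_F,k)$. The last statement also holds over $P$ for $F=f$.

**(F3)** [Dy, §6] Let $E$ be the endomorphism dg algebra of $K_f$, formed over $P$. The map $p\mapsto p\cdot\mathrm{id}$ identifies $P/J$ with the $\mathbb Z/2$-graded Hochschild cohomology of $E$.

**(F4)** [Se1, §§3–4] Exact triangles are defined in the cohomology category of any unital $A_\infty$-category, and unital $A_\infty$-functors preserve them. If shifts exist and every morphism extends to an exact triangle, then $H^0$ is triangulated. If moreover $H^0$ is idempotent complete and split-generated by $K$, then the category is quasi-equivalent to that of perfect modules over the endomorphism $A_\infty$-algebra of $K$.

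### Hochschild cochains

For a dg category $\mathcal X$, let $B\mathcal X$ be its bar construction. It is spanned by composable words $[a_1|\cdots|a_r]$ with $r\ge0$. Let $b$ be its differential, and let $\tau:B\mathcal X\to\mathcal X$ be the odd map sending $[a]$ to $a$ and all other words to zero.

Let $\mathcal Y$ be a dg category with the same objects. Write $C(\mathcal X,\mathcal Y)$ for the space of $k$-linear maps $B\mathcal X\to\mathcal Y$ preserving sources and targets. The component of *arity* $r$ is the restriction to words of length $r$. This space is a dg algebra under the cup product $\alpha\cdot\beta$ and the differential
$$\delta_0\alpha=d\alpha-(-1)^{|\alpha|}\alpha b.$$
Juxtaposition of maps denotes composition. The signs in $b$ are fixed by $\delta_0\tau+\tau\cdot\tau=0$.

Let $\rho,\rho':\mathcal X\to\mathcal Y$ be dg functors which are the identity on objects. The Hochschild differential with coefficients in the bimodule ${}_\rho\mathcal Y_{\rho'}$ is
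$$\delta_{\rho,\rho'}\alpha=\delta_0\alpha+(\rho\tau)\cdot\alpha-(-1)^{|\alpha|}\alpha\cdot(\rho'\tau).$$
The cup product of a $\delta_{\rho,\rho}$-cocycle and a $\delta_{\rho,\rho'}$-cocycle is a $\delta_{\rho,\rho'}$-cocycle. We write $\delta$ when $\rho=\rho'$ is an evident inclusion.

For a derivation $\vartheta$ of the graded category underlying $\mathcal X$, and a cochain $u=(u_X)$ of arity zero, the definitions give
$$\delta(\vartheta\tau)=[d,\vartheta]\tau,\qquad \delta u=du-(-1)^{|u|}\operatorname{ad}(u)\tau. \tag{2.1}$$

An even cochain $\eta\in C(\mathcal X,\mathcal X)$ determines an odd coderivation $\hat\eta$ of $B\mathcal X$ with $\tau\hat\eta=\eta$, and $\tau[b,\hat\eta]=-\delta\eta$. So if $\eta$ has no component of arity zero and
$$\delta\eta=0,\qquad \eta\hat\eta=0, \tag{2.2}$$
then $b+\hat\eta$ is an $A_\infty$-structure.

## 3. A valuation ring and a resolution of $Q$

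Order $\mathbb Z^n$ first by the degree $\sum w_ia_i$ and then lexicographically. Let $L$ be the field of Hahn series $\sum\lambda_ax^a$, that is, series with coefficients in $k$ and well-ordered support in $\mathbb Z^n$. Let $L_j$ consist of the series supported in degree $j$. Then $L_0$ is a field and $L=L_0((\pi))$, where $\pi$ is a fixed Laurent monomial of degree one. Put
$$V=L_0[[\pi]]=\prod_{j\ge0}L_j .$$
This is a discrete valuation ring containing $Q$, and $f$ is a unit times $\pi^e$.

For $S\subseteq\{1,\dots,n\}$, let $V_S\subseteq V$ be the subring of series supported on exponents with $a_i\geq0$ for all $i\notin S$. Thus $V_\varnothing=Q$ and $V_{\{1,\dots,n\}}=V$. Form the Čech complex
$$R^p=\prod_{i_0<\dots<i_p}V_{\{i_0,\dots,i_p\}},\qquad 0\le p\le n-1 .$$
It is a dg $Q$-algebra under the product $(aa')_{i_0\dots i_{p+q}}=a_{i_0\dots i_p}a'_{i_p\dots i_{p+q}}$.

**Lemma 3.1.** *The map $Q\to R$ is a quasi-isomorphism, and so is its part in each degree.*

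*Proof.* Let $W_U\subseteq V$ consist of the series supported on exponents with $\{i:a_i<0\}=U$. Then $V_S=\bigoplus_{U\subseteq S}W_U$. Also $W_{\{1,\dots,n\}}=0$, since elements of $V$ have nonnegative order.

The augmented complex is therefore a direct sum, over proper subsets $U$, of complexes with one copy of $W_U$ for each $S\supseteq U$. Each of these is contractible: fix $j\notin U$ and pair $S$ with $S\cup\{j\}$. The contraction preserves degrees. ∎

Let $\rho,\rho',\sigma:R\to V$ be the projections to the components indexed by $\{1\}$, $\{n\}$ and $\{1,n\}$, respectively. Let $\iota:V\to R$ be the inclusion of $R^{n-1}$. The following properties are immediate.

* The maps $\rho$ and $\rho'$ are homomorphisms of dg $Q$-algebras.
* The map $\iota:{}_\rho V_{\rho'}\to R$ is a closed bimodule map of parity $n-1$.
* The odd map $\sigma$ satisfies
$$\sigma(aa')=\sigma(a)\rho'(a')+(-1)^{|a|}\rho(a)\sigma(a'),\qquad[d,\sigma]=\rho'-\rho. \tag{3.1}$$
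* Since $n\ge3$,
$$\rho\iota=\rho'\iota=\sigma\iota=0. \tag{3.2}$$

The operators $x_i\partial_i$ act termwise on $L$ as derivations. Put $\mathsf e=\sum w_ix_i\partial_i$ and
$$\xi_i=x_i\partial_i-\frac{x_i\partial_if}{ef}\,\mathsf e,\qquad 1\le i\le n-1 .$$
These are degree-preserving derivations of $V$, and $\xi_i(f)=0$.

Let $T=\bigoplus Q\partial_i$. Let $\Lambda=\bigwedge_QT$ be the Koszul complex with differential $\kappa(\partial_i)=\partial_if$. We may regard $\xi_i$ as an element of $V\otimes_QT$. Then
$$\mathsf e\wedge\xi_1\wedge\dots\wedge\xi_{n-1}=(-1)^{n-1}w_nx_1\cdots x_n\,\partial_1\wedge\dots\wedge\partial_n.$$
Applying $\kappa$ gives
$$\xi_1\wedge\dots\wedge\xi_{n-1}=(-1)^{n-1}\frac{w_nx_1\cdots x_n}{ef}\,\kappa(\partial_1\wedge\dots\wedge\partial_n). \tag{3.3}$$

## 4. Matrix factorizations over $V$

Once a basis is chosen, derivations act entrywise on matrices.

**Lemma 4.1.** *For every matrix factorization $X$ of $f$ over $V$ and every $i$, there is an even endomorphism $\Gamma_i$ of $X$ with $[D,\Gamma_i]=\xi_i(D)$.*

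*Proof.* The equation says that the connection $\nabla=\xi_i+\Gamma_i$ along $\xi_i$ commutes with $D$. The existence of such a connection does not depend on the basis. By Smith normal form we may assume that $X$ has a basis $v_0,v_1$ with $Dv_1=\pi^jv_0$ and $Dv_0=f\pi^{-j}v_1$. Set
$$\nabla v_0=0,\qquad \nabla v_1=j\,\frac{\xi_i(\pi)}{\pi}\,v_1 .$$
This is defined over $V$, and it commutes with $D$ because $\xi_i(f)=0$. ∎

Put $s=\pi^{e-\ell}$. The next lemma accounts for the constant $\frac13$ in Theorem A.

**Lemma 4.2.** *Let $Y$ be a matrix factorization of $f$ over $V$. Let $X\subseteq Y$ be a subfactorization which is a direct summand as a graded module. There is an odd endomorphism $h$ of $Y$ with $[D,h]=s$ and $h(X)\subseteq X$.*

*Proof.* In $W=L\otimes_VY^0$ consider the lattices
$$M_0=Y^0\ \supseteq\ M_1=X^0+DY^1\ \supseteq\ M_2=DY^1\ \supseteq\ M_3=fM_0,$$
and put $M=M_0+\pi^{-\ell}M_1+\pi^{-2\ell}M_2$. Since $e\ge3\ell$, we have $M_j\subseteq\pi^{j\ell}M$ for $0\le j\le3$.

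By Nakayama's lemma, $M$ has a basis $B_0\sqcup B_1\sqcup B_2$ with $B_i\subseteq\pi^{-i\ell}M_i$. Let $p_i\in\operatorname{End}_L(W)$ be $s$ times the coordinate projection onto the span of $B_i$. Then $p_0+p_1+p_2=s$ and $p_i(M_{i+1})\subseteq s\pi^\ell M_i=fM_i$. Using $fM_0\subseteq M_2$, we obtain
$$p_0M_1\subseteq fM_0,\qquad p_1M_2\subseteq fM_1,\qquad p_1M_0\subseteq M_1,\qquad p_2M_0\subseteq M_2 .$$

Choose projections $\epsilon_0:M_0\to X^0$ and $\epsilon_2:M_2\to DX^1$. Both extend to projections of $W$ onto $U=L\otimes X^0$. They satisfy
$$(1-\epsilon_0)M_2\subseteq M_1,\qquad(1-\epsilon_2)M_1\subseteq M_2,\qquad\epsilon_2M_1\subseteq M_1.$$
Define
$$p=p_0\epsilon_0+(1-\epsilon_2)p_1+p_2,\qquad p'=p_0(1-\epsilon_0)+\epsilon_2p_1 .$$
Then $p+p'=s$, and the displayed inclusions give $pM_0\subseteq M_2$ and $p'M_2\subseteq fM_0$. Clearly $p'U\subseteq U$, so also $pU\subseteq U$.

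The map $D$ is invertible over $L$. Put $h=D^{-1}p$ on $Y^0$ and $h=f^{-1}p'D$ on $Y^1$. Then $h$ preserves $Y$ and $L\otimes X$, hence also their intersection $X$. Finally, $Dh+hD$ equals $p+p'=s$ on $Y^0$ and $D^{-1}(p'+p)D=s$ on $Y^1$. ∎

## 5. A deformation with the same triangulated category

Define a dg category $\mathcal C$ as follows. An object is a matrix factorization $X$ of $f$ over $Q$, with chosen bases of $X^0$ and $X^1$, together with an odd endomorphism $h_X$ and even endomorphisms $\Gamma_{i,X}$ of $V\otimes_QX$ satisfying
$$[D,h_X]=s,\qquad[D,\Gamma_{i,X}]=\xi_i(D)\quad(1\le i\le n-1). \tag{5.1}$$
The morphism complexes are those of $\mathrm{MF}(f)$; they ignore the extra data. By Lemmas 4.1 and 4.2 every factorization admits such data, so $\mathcal C\to\mathrm{MF}(f)$ is an equivalence.

Keep the objects of $\mathcal C$ and extend scalars in the morphism complexes:
$$\mathcal D=V\otimes_Q\mathcal C,\qquad\mathcal A=R\otimes_Q\mathcal C .$$
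The cone of $Q\to R$ is bounded and acyclic, and the morphism modules of $\mathcal C$ are free. Hence $\mathcal C\to\mathcal A$ is a quasi-equivalence. The maps $\rho,\rho',\sigma,\iota$ extend to maps between $\mathcal A$ and $\mathcal D$ with all the properties listed in §3.

Let $\xi$ be a derivation of $Q$ or of $V$. Define an odd cochain on $\mathcal C$ or $\mathcal D$, respectively, by
$$A_\xi=\xi(D)+\xi\tau.$$
We have $[D,\xi(D)]=\xi(f)$ and $[d,\xi]=-\operatorname{ad}(\xi(D))$. So (2.1) gives
$$\delta A_\xi=\xi(f). \tag{5.2}$$
By (2.1), (5.1) and (5.2), the following are cocycles in $C(\mathcal D,\mathcal D)$, concentrated in arity one:
$$\Theta=s-\delta h=-\operatorname{ad}(h)\tau,\qquad \Xi_i=A_{\xi_i}-\delta\Gamma_i=(\xi_i+\operatorname{ad}\Gamma_i)\tau. \tag{5.3}$$
Here $\Theta$ is even and the $\Xi_i$ are odd.

For odd cochains write
$$\operatorname{Alt}(\alpha_1,\dots,\alpha_p)=\frac1{p!}\sum_{\mu\in S_p}\operatorname{sgn}(\mu)\,\alpha_{\mu(1)}\cdot\ldots\cdot\alpha_{\mu(p)}.$$
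Fix $c\in V$, to be chosen in §6. Then
$$\omega=c\,\Theta\cdot\operatorname{Alt}(\Xi_1,\dots,\Xi_{n-1})$$
is a cocycle on $\mathcal D$ of parity $n-1$, concentrated in arity $n$. Applying $\rho$ to each argument gives a $\delta_{\rho,\rho}$-cocycle $\rho^*\omega\in C(\mathcal A,\mathcal D)$.

By (3.1),
$$\delta_{\rho,\rho'}(\sigma\tau)=(\rho'-\rho)\tau=-\delta_{\rho,\rho'}(1).$$
So $1+\sigma\tau$ is an even $\delta_{\rho,\rho'}$-cocycle. Since $\iota$ is a closed bimodule map,
$$\eta=\iota\big(\rho^*\omega\cdot(1+\sigma\tau)\big)\in C(\mathcal A,\mathcal A) \tag{5.4}$$
is an even cocycle. It is concentrated in arities $n$ and $n+1$.

The values of $\eta$ lie in the image of $\iota$. By (3.2), $\eta$ vanishes if any argument lies in that image. Hence $\eta\hat\eta=0$, and by (2.2) the coderivation $b+\hat\eta$ defines an $A_\infty$-category $\mathcal A_\eta$. It is strictly unital, because $\eta$ vanishes if any argument is an identity morphism.

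Since $n\ge3$, the operations of arities one and two are unchanged. Thus $H^*\mathcal A_\eta=H^*\mathcal C$ as graded categories.

**Proposition 5.1.** *This identification matches exact triangles. Thus $H^0\mathcal A_\eta\simeq\underline{\mathrm{CM}}(Q/(f))$ as triangulated categories.*

*Proof.* Shifts are determined by the odd isomorphisms in the graded cohomology category, so they agree.

Let $\mathcal B\subseteq\mathcal C$ have the same objects, and only those morphisms $\phi$ with $[h,\phi]=0$. It is a dg subcategory, because $\operatorname{ad}(h)$ is a derivation and $[d,\operatorname{ad}h]=\operatorname{ad}(s)=0$. The factor $\Theta$ makes $\eta$ vanish on words in $\mathcal B$. The inclusion $\mathcal B\to\mathcal A_\eta$ is therefore a strict unital $A_\infty$-functor.

The category $\mathcal B$ has cones. For a closed even morphism $\phi:X\to Y$ of $\mathcal B$, equip $Y\oplus X[1]$ with
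$$D=\begin{pmatrix}D_Y&\phi\\0&-D_X\end{pmatrix},\qquad h=\begin{pmatrix}h_Y&0\\0&-h_X\end{pmatrix},$$
and with any $\Gamma_i$ given by Lemma 4.1. Then $[D,h]=s$, and both inclusions and both projections belong to $\mathcal B$. So the standard triangle on $\phi$ is exact in $\mathcal B$. By (F4) it is exact both in $\mathcal C$ and in $\mathcal A_\eta$.

Every morphism $X\to Y$ of $H^0\mathcal C$ is isomorphic, as an arrow, to one coming from $\mathcal B$. Indeed, after adding the contractible factorization $\operatorname{Cone}(\mathrm{id}_X)$ to $Y$, we may assume that it is split injective on underlying modules. Lemma 4.2 then supplies compatible $h_X$ and $h_Y$. Changing these data replaces the objects by isomorphic ones.

Consequently every exact triangle of $\mathcal C$ is exact in $\mathcal A_\eta$. In particular $H^0\mathcal A_\eta$ is triangulated. An exact triangle is determined up to isomorphism by its first morphism, so the two classes of exact triangles coincide. ∎

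## 6. The Hochschild class of the deformation

**Proposition 6.1.** *One can choose $c\in V$, a finite sum of homogeneous elements, so that $\eta|_{\mathcal C}$ is cohomologous in $C(\mathcal C,\mathcal A)$ to the arity-zero cocycle $g$.*

*Proof.* Define a $Q$-linear map
$$\chi:\Lambda\to C(\mathcal C,\mathcal C),\qquad \chi(\partial_{i_1}\wedge\dots\wedge\partial_{i_p})=\operatorname{Alt}(A_{\partial_{i_1}},\dots,A_{\partial_{i_p}}).$$
Here $Q$ acts on the values of cochains. By (5.2) and the Leibniz rule, $\chi$ is a chain map. Extension of scalars gives chain maps
$$\chi_V:V\otimes_Q\Lambda\to C(\mathcal C,\mathcal D),\qquad\chi_R:R\otimes_Q\Lambda\to C(\mathcal C,\mathcal A),$$
which are compatible with $\iota$.

We have $\chi_V(\xi_i)=A_{\xi_i}|_{\mathcal C}$. By (5.3), $\omega|_{\mathcal C}$ is therefore cohomologous to $\chi_V(cs\,\xi_1\wedge\dots\wedge\xi_{n-1})$. Also $\eta|_{\mathcal C}=\iota(\omega|_{\mathcal C})$, because $\sigma$ vanishes on $\mathcal C$. It thus suffices to find $c$ such that the cycles
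$$g\qquad\text{and}\qquad\iota(cs\,\xi_1\wedge\dots\wedge\xi_{n-1})$$
are homologous in $R\otimes_Q\Lambda$.

Series of sufficiently large order lie in $JQ$ and are boundaries. By linearity we may therefore assume that $g$ is homogeneous, of degree $q\ge N$.

Consider the ordinary Čech complex, with terms $\check C^p=\prod_{|S|=p+1}P[x_i^{-1}:i\in S]$. Tensor it over $P$ with the polynomial version of the Koszul complex $\Lambda$. Give $\partial_i$ degree $e-w_i$, so that $\kappa$ preserves degrees. The ideal $J$ becomes the unit ideal when any $x_i$ is inverted, so the total complex is acyclic. Hence $g$ is the boundary of an element
$$y_0+\dots+y_{n-1},\qquad y_p\in\check C^p\otimes\Lambda^{p+1},$$
which is homogeneous of degree $q$.

For $p\le n-2$, the coefficients of $y_p$ have degree at least $q-(n-1)e\ge0$. So these $y_p$ belong to $R\otimes\Lambda$. The last term is $y_{n-1}=z\,\partial_1\wedge\dots\wedge\partial_n$, where $z$ is a Laurent polynomial of degree $q-ne+\sum w_i$.

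Subtracting the boundary of $y_0+\dots+y_{n-2}$ shows that $g$ is homologous in $R\otimes\Lambda$ to $\pm\iota\big(z\,\kappa(\partial_1\wedge\dots\wedge\partial_n)\big)$. By (3.3) this has the required form, with
$$c=\pm\frac{efz}{w_n\,s\,x_1\cdots x_n}.$$
This element is homogeneous of degree $q-ne+\ell=q-N\ge0$, so it lies in $V$. ∎

Fix this choice of $c$.

## 7. Identifying the deformed category

**Proposition 7.1.** *The $A_\infty$-category $\mathcal A_\eta$ is quasi-equivalent to $\mathrm{MF}(f+g)$, with $K_f$ corresponding to $K_{f+g}$.*

Theorem A follows from Propositions 5.1 and 7.1 and (F1). To prove Proposition 7.1 we compare the endomorphism algebras of the two generators.

### Gradings

Write $f=\sum x_if_i$ with $f_i$ homogeneous of degree $e-w_i$, and let $K=K_f$. Give $\theta_i$ degree $w_i-e/2$, so that $D$ has degree $e/2$. Taking homogeneous components in (5.1), we may choose $h_K$ of degree $e/2-\ell$ and each $\Gamma_{i,K}$ of degree $0$. Regard $K$ as an object of $\mathcal C$ with these choices.

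Give an element of $R^p$ with components in $L_j$ the degree $j+pe/2$. Let $E\subseteq\mathcal C(K,K)$ and $E'\subseteq\mathcal A(K,K)$ be the spans of the homogeneous elements. Then $E$ is the algebra in (F3). Both algebras are graded by $\frac12\mathbb Z$ and bounded below, and their differentials have degree $e/2$. Their completions are $\mathcal C(K,K)$ and $\mathcal A(K,K)$.

By Lemma 3.1, $E\subseteq E'$ is a graded quasi-isomorphism. By (F2), its cohomology lies in the degrees $\sum_{i\in S}(e/2-w_i)$, for subsets $S$. In particular,
$$H(E')\text{ vanishes in degrees }\ge ne/2. \tag{7.1}$$

Give a word $[a_1|\cdots|a_r]$ the degree $\sum(\deg a_i-e/2)$. Then $b$, $\tau$ and $\delta$ have degree $e/2$, and cup products add degrees. A cochain from $E$ to $\mathcal A(K,K)$ has homogeneous components in $C(E,E')$, and taking components is compatible with $\delta$. Below we use formal sums of homogeneous cochains whose degrees are bounded below. The *order* of such a sum is its least degree.

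On $K$, the ingredients of (5.4) have degrees
$$\deg\Theta=e-\ell,\qquad\deg\Xi_i=\tfrac e2,\qquad\deg(1+\sigma\tau)=0,\qquad\deg\iota=(n-1)\tfrac e2 .$$
Thus $\eta$ restricts to a cochain on $E'$ of order at least $N$.

**Lemma 7.2.** *Let $\varepsilon\in C(E,E')$ be an even cocycle, homogeneous of degree $q\ge N$, with no component of arity zero.*

1. *If $q\ge ne$, then $\varepsilon$ is a coboundary.*
2. *If $\varepsilon$ is a coboundary, then $\varepsilon=\delta\beta$ for an odd cochain $\beta$ of degree $q-e/2$ with no component of arity zero.*

*Proof.* (1) A graded quasi-isomorphism of coefficient bimodules induces an isomorphism on Hochschild cohomology in each degree. So we may replace $E'$ by $E$. By (F3), and by taking homogeneous components, a cocycle of degree $q$ is cohomologous to a polynomial of degree $q$. This polynomial lies in $J$, since $q>ne-2\sum w_i$.

(2) Choose an odd homogeneous $\beta$ with $\delta\beta=\varepsilon$. Its arity-zero component is a cycle of $E'$ of degree $q-e/2\ge ne/2$. By (7.1) it equals $du$ for some even homogeneous $u$. Replace $\beta$ by $\beta-\delta u$. ∎

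### Proof of Proposition 7.1

Write $g=\sum x_ig_i$ with $g_i$ of order at least $N-w_i$, and put $\gamma=\sum g_i\theta_i$. Then $K_{f+g}$ is the module $K$ with differential $D+\gamma$, and $[D,\gamma]=g$. So $\operatorname{End}(K_{f+g})$ is the completion of $E$ with differential $d+\operatorname{ad}\gamma$. Its bar differential is $b+\hat\zeta$, where by (2.1)
$$\zeta=-\operatorname{ad}(\gamma)\tau=g-\delta\gamma .$$
The cocycle $\zeta$ has order at least $N$. By Proposition 6.1, every homogeneous component of $\zeta-\eta|_E$ is a coboundary.

We construct an $A_\infty$-morphism from the structure $b+\hat\zeta$ to the structure $b+\hat\eta$. Let $\beta$ be an odd formal sum of cochains in $C(E,E')$, of order at least $N-e/2$ and with no component of arity zero. Let $\Psi_\beta$ be the map of bar coalgebras with $\tau\Psi_\beta=\tau-\beta$. Thus $\Psi_0$ is the inclusion. Put
$$G_\beta=(b+\hat\eta)\Psi_\beta-\Psi_\beta(b+\hat\zeta).$$
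This is a coderivation along $\Psi_\beta$, so it vanishes if and only if $O(\beta):=-\tau G_\beta$ does. Expanding gives
$$O(\beta)=\big(\zeta-\eta|_E-\delta\beta\big)+\big(\beta\cdot\beta-\beta\hat\zeta-\eta(\Psi_\beta-\Psi_0)\big). \tag{7.2}$$
This cochain has no component of arity zero.

The map $\hat\zeta$ has order at least $N-e/2$, and $\Psi_\beta-\Psi_0$ has order at least $N-e$. So the second bracket in (7.2) has order at least
$$2N-e\ \ge\ (2n-\tfrac53)e\ \ge\ ne .$$
By Lemma 7.2(2) we can choose $\beta$ so that the first bracket vanishes. Then $O(\beta)$ has order at least $ne$.

Suppose now that $O(\beta)$ has lowest nonzero component $\varepsilon$, of degree $q\ge ne$. The lowest component of the identity
$$(b+\hat\eta)G_\beta+G_\beta(b+\hat\zeta)=0$$
says that $\delta\varepsilon=0$. By Lemma 7.2, $\varepsilon=\delta\beta'$ with $\beta'$ of degree $q-e/2$ and with no component of arity zero. Replacing $\beta$ by $\beta+\beta'$ subtracts $\varepsilon$ from the first bracket in (7.2). It changes the second bracket only in degrees at least $q+N-e>q$. Hence the order of $O(\beta)$ increases.

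All degrees lie in $\frac12\mathbb Z$, so iteration produces a formal sum $\beta$ with $O(\beta)=0$.

In each fixed arity, the homogeneous components of $\tau-\beta$ shift degrees by amounts tending to infinity. They therefore sum to continuous multilinear maps on the completions. We obtain an $A_\infty$-morphism
$$\operatorname{End}(K_{f+g})\longrightarrow\mathcal A_\eta(K,K).$$
Its linear part is the inclusion plus terms of positive degree. The differential of its source is $d$ plus terms of degree greater than $e/2$. So the cone of the linear part is complete, and the leading part of its differential is that of the acyclic cone of $E\to E'$. By successive approximation it is acyclic. Thus the morphism is a quasi-isomorphism.

By (F1), (F2) and Proposition 5.1, both $H^0\mathrm{MF}(f+g)$ and $H^0\mathcal A_\eta$ are idempotent complete triangulated categories. They are split-generated by $K_{f+g}$ and $K$, respectively. Now (F4) gives the required quasi-equivalence. This proves Proposition 7.1 and Theorem A. ∎

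**Remark.** We have shown that $\mathrm{MF}(f)$ and $\mathrm{MF}(f+g)$ have $A_\infty$-models, with the same objects and morphism spaces, which differ only in the operations $m_n$ and $m_{n+1}$. In view of Theorem B, no fixed number of $A_\infty$-operations suffices for reconstruction in all dimensions.

## 8. Proofs of Theorem B and Corollary C

Let $k=\mathbb C$, let all $w_i=1$, and let $f=\sum x_i^e$ with $e\ge6n$. Then $J=(x_1^{e-1},\dots,x_n^{e-1})$.

**Proof of Theorem B(1).** Put $g=(x_1\cdots x_n)^{e-2}$ and $F=f+g$. Since $n(e-2)\ge(n-\frac13)e$, Theorem A applies.

The Tjurina number of $f$ is $(e-1)^n$. The Tjurina ideal $I=(F,\partial_1F,\dots,\partial_nF)$ contains
$$\sum x_i\partial_iF-eF=\big(n(e-2)-e\big)\,g .$$
Its ideal of initial forms therefore contains both $J$ and $g\notin J$. Hence $\dim Q/I<(e-1)^n$.

Suppose that $Q/(F)\cong Q/(f)$ as abstract rings. Transporting the Euler derivation gives a derivation of $Q/(F)$, possibly not $\mathbb C$-linear, which sends each $x_i$ to the class of some $a_i\equiv x_i\pmod{\mathfrak m^2}$. Since $F$ is a polynomial with integer coefficients, $\sum a_i\partial_iF=uF$ for some $u\in Q$. Comparing initial forms gives $u(0)=e$, so $I=(\partial_1F,\dots,\partial_nF)$. The initial forms $ex_i^{e-1}$ of these generators are a regular sequence, so $I$ has colength $(e-1)^n$. This is a contradiction. ∎

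**Proof of Theorem B(2).** Let $H\subset\mathrm{GL}_n(\mathbb C)$ be the stabilizer of $f$. Its Lie algebra consists of the linear syzygies of the $x_i^{e-1}$, and so is zero. Thus $H$ is finite.

Let $g,g'$ be forms of degree $N$, and suppose $Q/(f+g)\cong Q/(f+g')$ as $\mathbb C$-algebras. We claim that
$$g'\equiv a\,\lambda(g)\pmod J\qquad\text{for some }a\in\mathbb C^\times,\ \lambda\in H. \tag{8.1}$$

There are an automorphism $\varphi$ of $Q$ and a unit $u$ with $u\,\varphi(f+g)=f+g'$. Write $u=v^e$, and define an automorphism $\varphi'$ by $\varphi'(x_i)=v\,\varphi(x_i)$. Then
$$\varphi'(f)+v^{e-N}\varphi'(g)=f+g'.$$
So the linear part $\lambda$ of $\varphi'$ lies in $H$. Write $\varphi'=\exp(\xi)\circ\lambda$, where $\xi$ is a derivation with $\xi(\mathfrak m)\subseteq\mathfrak m^2$. With $a=v(0)^{e-N}$ we get
$$\exp(\xi)f-f\equiv g'-a\,\lambda(g)\pmod{\mathfrak m^{N+1}} .$$
The left side is zero or has the same initial form as $\xi(f)\in JQ$. Since $J$ is homogeneous, (8.1) follows.

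The algebra $P/J$ is Gorenstein with socle degree $n(e-2)$. Hence
$$\dim(P/J)_N=\dim(P/J)_{\ell-2n}=\binom{\ell-n-1}{n-1}.$$
For large $e$ we can therefore choose forms $g_0,\dots,g_r$ of degree $N$ which are linearly independent modulo $J$. Consider
$$A_t=Q\big/\big(f+g_0+t_1g_1+\dots+t_rg_r\big),\qquad t\in\mathbb C^r .$$
By Theorem A, every $\underline{\mathrm{CM}}(A_t)$ is triangle equivalent to $\underline{\mathrm{CM}}(Q/(f))$. Distinct values of $t$ give distinct points of $\mathbb P((P/J)_N)$. By (8.1), each isomorphism class occurs at most $|H|$ times. ∎

**Proof of Corollary C.** Take $r\ge1$. The dg singularity categories of the $A_t$, with their usual $\mathbb Z$-grading, are all enhancements of $D_{sg}(Q/(f))$. Complete isolated hypersurface singularities over $\mathbb C$ of equal dimension with $\mathbb C$-linearly quasi-equivalent dg singularity categories are isomorphic [HK, Theorem 5.9; Ka, Theorem 1.4]. The $A_t$ fall into uncountably many isomorphism classes, which proves the corollary. ∎

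## References

[Bu] R.-O. Buchweitz, *Maximal Cohen–Macaulay modules and Tate cohomology*, Math. Surveys Monogr. 262, AMS, 2021.

[Dy] T. Dyckerhoff, *Compact generators in categories of matrix factorizations*, Duke Math. J. 159 (2011); arXiv:0904.4713.

[Ei] D. Eisenbud, *Homological algebra on a complete intersection, with an application to group representations*, Trans. Amer. Math. Soc. 260 (1980).

[Es] Ö. Esentepe, *The cohomology annihilator of a curve singularity*, J. Algebra 541 (2020).

[HK] Z. Hua and B. Keller, *Cluster categories and rational curves*, Geom. Topol. 28 (2024); arXiv:1810.00749.

[JKM] G. Jasso, B. Keller and F. Muro, *The Donovan–Wemyss conjecture via the derived Auslander–Iyama correspondence*, arXiv:2301.11593.

[Ka] M. Kalck, *Classifying dg-categories of matrix factorizations*, arXiv:2108.03292.

[Kn] H. Knörrer, *Cohen–Macaulay modules on hypersurface singularities I*, Invent. Math. 88 (1987).

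[Pu] T. J. Puthenpurakal, *On the stable category of maximal Cohen–Macaulay modules over Gorenstein rings*, arXiv:2107.05237.

[RSV] A. Rizzardo, J. Symons and M. Van den Bergh, *New examples of non-unique enhancements for triangulated categories*, arXiv:2603.25117.

[RV] A. Rizzardo and M. Van den Bergh, *A note on non-unique enhancements*, arXiv:1701.00830.

[Sch] M. Schlichting, *A note on K-theory and triangulated categories*, Invent. Math. 150 (2002).

[Se1] P. Seidel, *Fukaya categories and Picard–Lefschetz theory*, European Mathematical Society, 2008.

[Se2] P. Seidel, *Homological mirror symmetry for the genus two curve*, J. Algebraic Geom. 20 (2011).

[Ta] Y. Takashima, *Singularity categories of simple singularities in positive characteristic*, arXiv:2608.27738.
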